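# Many-body unique continuation and the Hohenberg–Kohn theorem for form-bounded potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ particles in $\mathbb R^3$ whose external and pair potentials are only form-bounded. For all infinitesimally form-bounded potentials, we show that the density of an eigenfunction has full support. We also prove strong unique continuation from every configuration that satisfies a pointwise condition, however singular the potentials are elsewhere. We deduce the Hohenberg–Kohn theorem for every infinitesimally form-bounded interaction that is locally $L^{3/2}$ either near the origin or near infinity, with external potentials in $L^{3/2}+L^\infty$. For the Coulomb interaction, we obtain it for every external potential of relative form bound less than one.

&nbsp;

Density Functional Theory rests on the theorem of Hohenberg and Kohn [HK], by which the ground state density determines the external potential up to a constant. The first half of the proof is variational and works whenever the energy makes sense. In the second half one divides by the ground state. Lieb [Li] pointed out that this requires a unique continuation property (UCP) in $\mathbb R^{3N}$; see also [La, LLS].

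The Hamiltonian is well defined as soon as the potentials have a small enough form bound relative to the Laplacian. Whether the UCP holds in this generality is a question that goes back to Simon [Si, Section C.9] and is asked again in [KS, Ga]. For one particle in $\mathbb R^3$, the UCP is known for $L^{3/2}_{\rm loc}$ by Jerison and Kenig [JK], for the Kato class by Sawyer [Sa], and for a sufficiently small form bound by Kinzebulatov and Shartser [KS].

Much less is available for $N$ particles. Georgescu [Ge] and Schechter and Simon [SS] proved continuation from open sets under hypotheses on the square of the potential. Garrigue [Ga] proved the strong UCP and the Hohenberg–Kohn theorem for potentials in $L^p_{\rm loc}(\mathbb R^3)$ with $p>2$. As far as we know, this is still the best exponent for interacting particles, and it is the one in Csirik's recent extension to the Pauli–Fierz model [Cs]. Corso [Co] has treated form-bounded distributional potentials for non-interacting particles.

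In this article we prove many-body unique continuation at the level of quadratic forms. The main observation is that, in three dimensions, the inverse modulus of the conjugated Laplacian is an *average of Galilean boosts* of $(-\Delta)^{-1}$. A form bound therefore passes directly to a Carleman estimate, provided the gradient of the weight has a component along the coordinate on which the potential depends. We then choose weights for which this can fail only at harmless places.

The half-power spaces that we use come from Haberman and Tataru [HT]. Their $L^p$ embeddings are due to Haberman [Ha], and Caro and Rogers [CR] proved Carleman estimates in them. Gluing local parametrices is an idea of Koch and Tataru [KT].

## 1. Main results

### 1.1. Strong unique continuation property

Inequalities between operators are meant in the sense of forms, and $\|\cdot\|_A$ is the norm of $L^2(A)$. We say that $V\in L^1_{\rm loc}(\mathbb R^3)$ has *local form bound $a$* if for every $R$ there is $c_R$ such that
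$$|V|\,1_{B_R}\le a(-\Delta)+c_R .$$
We call $V$ *form small* if this holds for all $a>0$. The space $L^{3/2}_{\rm loc}$ and the local Kato class consist of form small potentials. Such a potential need not be in $L^p$ on any open set for any $p>1$: every integrable function of one coordinate is form small.

Let $b(V;y,r)$ be the best constant in
$$|V|\,1_{B(y,r)}\le b(V;y,r)\,(-\Delta).$$
The point $y$ is *regular* for $V$ if $b(V;y,r)=O(r^2)$ as $r\to0$. The Sobolev inequality gives $b(V;y,r)\le C\|V\|_{L^{3/2}(B(y,r))}$. Hence almost every point of an open set on which $V$ is locally $L^{3/2}$ is regular.

Let $n\ge3$. Take a finite nonempty family of linear maps $\pi_\alpha:\mathbb R^n\to\mathbb R^3$ with $\pi_\alpha\pi_\alpha^*=1$, and functions $V_\alpha\ge0$ on $\mathbb R^3$. We consider $\Psi\in H^1_{\rm loc}$, with values in a separable Hilbert space, such that $\Delta\Psi\in L^1_{\rm loc}$ and
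$$|\Delta\Psi|\le \mathcal V|\Psi|+K\big(|\Psi|+|\nabla\Psi|\big),\qquad \mathcal V=\sum_\alpha V_\alpha\circ\pi_\alpha , \tag{1}$$
for a constant $K$. A point $Y\in\mathbb R^n$ is *regular* if $\pi_\alpha Y$ is regular for $V_\alpha$ for each $\alpha$. We say that $\Psi$ *vanishes to infinite order* at $Y$ if $\|\Psi\|_{B(Y,r)}=O(r^k)$ for all $k$.

**Theorem 1 (Strong UCP).** *Let all the $V_\alpha$ be form small, and let $\Psi$ satisfy (1) in $\mathbb R^n$.*

*(i) If $\Psi$ vanishes to infinite order at a regular point, or on a set of regular points of positive measure, then $\Psi=0$.*

*(ii) Let $f$ be real and smooth near a point $Y$, with $\pi_\alpha\nabla f(Y)\ne0$ for all $\alpha$. If $\Psi=0$ on $\{f>f(Y)\}$ near $Y$, then $\Psi=0$ near $Y$.*

In (i), the regular point need not have any regular neighbours. For a single singular potential we need neither regular points nor smallness. Write $X=(x,X')\in\mathbb R^3\times\mathbb R^{n-3}$ and
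$$Q(r,\rho)=\{|x|<r,\ |X'|<\rho\},\qquad Q(r)=Q(r,r).$$

**Theorem 2.** *Let $n\ge4$ and $\mathcal V(X)=V(x)$, where $V$ has local form bound $a<1$. There is a constant $L_a\geq1$ with the following property. If $\Psi$ satisfies (1) in $Q(L_aR)$ and vanishes there whenever $x\in G$, where $G\subset B_R$ has positive measure, then $\Psi=0$ in $Q(R)$.*

### 1.2. Application to $N$-body operators

For real $v$ and real even $w$, let
$$H^N(v)=-\sum_{j=1}^N\Delta_{x_j}+\sum_{j=1}^Nv(x_j)+\sum_{j<k}w(x_j-x_k)$$
act on functions from $\mathbb R^{3N}$ to $\mathbb C^q$. A solution of $H^N(v)\Psi=E\Psi$ satisfies (1) with $K=|E|$ and
$$\pi_jX=x_j,\quad V_j=|v|,\qquad \pi_{jk}X=\frac{x_j-x_k}{\sqrt2},\quad V_{jk}=|w(\sqrt2\,\cdot)| .$$
The density $\rho_\Psi$ is the sum of the $N$ one-particle marginals of $|\Psi|^2$. We write $X'=(x_2,\dots,x_N)$.

**Corollary 3 (UCP for many-body Schrödinger operators).** *Let $0\ne\Psi\in H^1(\mathbb R^{3N},\mathbb C^q)$ solve $H^N(v)\Psi=E\Psi$.*

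*(i) If $v$ and $w$ are form small, then $\rho_\Psi$ does not vanish identically on any ball. Moreover $\Psi\neq0$ at almost every regular configuration.*

*(ii) Suppose in addition that $N\ge2$ and that $v,w$ are locally bounded on $\{|x|>R\}$. If $|G|>0$, then $\Psi$ does not vanish identically on $\{x_1\in G,\ |x_j|>R\text{ for }j\ge2\}$.*

*(iii) Suppose instead that $|v|\le a(-\Delta)+c$ with $a<1$, and that $w^2\le c(1-\Delta)$. If*
$$1_S(x_1)\Psi=1_{S'}(X')\Psi$$
*for measurable sets $S$ and $S'$, then $S$ or its complement is a null set.*

In cases (ii) and (iii) it follows that $\rho_\Psi>0$ almost everywhere. In (iii), take $S=\{\rho_\Psi>0\}$ and $S'=\mathbb R^{3(N-1)}$.

### 1.3. Hohenberg–Kohn theorem

Assume that
$$|v_1|,\,|v_2|\le a(-\Delta)+c\ \text{ for some }a<1,\qquad |w|\le\varepsilon(-\Delta)+c_\varepsilon\ \text{ for all }\varepsilon>0. \tag{2}$$
By the KLMN theorem, the forms of $H^N(v_1)$ and $H^N(v_2)$ are then closed on $H^1$. Ground states are taken among fermions, bosons or distinguishable particles, with any spin, and they may be degenerate.

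**Theorem 4 (Hohenberg–Kohn).** *Assume (2) and one of the following conditions.*

*(a) $v_1\in L^{3/2}_{\rm loc}(\mathbb R^3)$, and $w$ is locally $L^{3/2}$ either inside or outside some ball centred at the origin.*

*(b) $v_1$ is form small, and $v_1$ and $w$ are locally bounded outside some ball.*

*(c) $w^2\le c(1-\Delta)$, as is the case for the Coulomb interaction.*

*If normalised ground states of $H^N(v_1)$ and $H^N(v_2)$ have the same density, then $v_1-v_2$ is constant.*

Case (a) contains Lieb's class $L^{3/2}+L^\infty$. It allows us to add to $w$ any compactly supported form small potential, or any infinitesimally form-bounded potential supported away from the origin. In case (b), both potentials have arbitrary form small singularities in a bounded region. In case (c), nothing is asked of $v_1,v_2$ beyond (2). It covers for instance $\sum_kc_k|x-R_k|^{-2}$ with $\sum_k|c_k|<1/4$ and centres that are dense in $\mathbb R^3$.

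These results do not settle every case. We do not prove the strong UCP at non-regular configurations, nor the Hohenberg–Kohn theorem under (2) alone. We also do not treat positive parts that are merely locally integrable, which [LLS] allows.

*Proof.* We begin as in [HK, Li]. Let $\Psi_i$ be the ground states, $E_i$ their energies, $\rho$ their density, and $u=v_1-v_2$. Using each state as a trial state for the other operator gives
$$E_1\le E_2+\int u\rho,\qquad E_2\le E_1-\int u\rho .$$
Both are therefore equalities, and $\Psi=\Psi_2$ is a ground state of both operators. Subtracting the two equations, we get
$$\Big(\sum_{j=1}^Nu(x_j)-c_0\Big)\Psi=0,\qquad c_0=E_1-E_2 . \tag{3}$$
We apply Corollary 3 with $v=v_1$. For $N=1$ there is no interaction and (c) applies, so in (a) and (b) we assume $N\ge2$.

*(a)* Let $\Omega$ be the open set where all the $x_j-x_k$ lie in the region in which $w$ is locally $L^{3/2}$. Almost every point of $\Omega$ is regular. By Corollary 3(i) and (3), $\sum_ju(x_j)=c_0$ almost everywhere on $\Omega$. For any $y\in\mathbb R^3$, the set $\Omega$ contains a product of balls, the first of which is centred at $y$. By Fubini's theorem $u$ is constant near $y$. Thus $u$ is constant.

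*(b)* Let $R$ be as in Corollary 3(ii). The same argument on $\{|x_j|>R,\ |x_j-x_k|>R\}$ shows that $u=c_0/N$ on $\{|x|>R\}$. Put $G=\{u\ne c_0/N\}$. By (3), $\Psi=0$ when $x_1\in G$ and $|x_j|>R$ for $j\ge2$. Hence $|G|=0$.

*(c)* For $s\in\mathbb R$, let $S=\{u>s\}$ and $S'=\{c_0-\sum_{j\ge2}u(x_j)>s\}$. By (3), $1_S(x_1)\Psi=1_{S'}(X')\Psi$. Corollary 3(iii) shows that each set $\{u>s\}$ is null or has null complement, so $u$ is constant. ∎

## 2. Proof of Theorems 1 and 2

### Step 1. Density points of the zero set are zeros of infinite order

Suppose that $V$ has local form bound $a$. Then all the $b(V;y,r)$ are finite, by Hardy's inequality, and
$$\limsup_{r\to0}\ \sup_{|y|\le R}b(V;y,r)\le a . \tag{4}$$
To see (4), let $\chi$ equal $1$ on $B(y,r)$, vanish outside $B(y,\sqrt r)$, and be affine in $\log|x-y|$ in between. Hardy's inequality gives
$$\|\nabla(\chi f)\|\le\Big(1+\frac4{\log(1/r)}\Big)\|\nabla f\|,\qquad \|\chi f\|\le2\sqrt r\,\|\nabla f\| .$$
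It remains to apply the form bound to $\chi f$.

Put $a'=1/2$ in Theorem 1 and $a'=(1+a)/2$ in Theorem 2. By (4), for $r$ small and locally uniformly in $Y$,
$$\mathcal V\,1_{B(Y,r)}\le a'(-\Delta). \tag{5}$$
For a cutoff $\chi$ we have $\|\nabla(\chi\Psi)\|^2=\||\nabla\chi|\Psi\|^2-\operatorname{Re}\langle\chi^2\Psi,\Delta\Psi\rangle$. Together with (1) and (5), this gives the Caccioppoli inequality
$$\|\nabla\Psi\|_{B(Y,r)}\le Cr^{-1}\|\Psi\|_{B(Y,2r)} . \tag{6}$$

We now follow de Figueiredo and Gossez [FG]. By the Hölder and Sobolev inequalities and (6),
$$\|\Psi\|_{B(Y,r)}\le C\Big(\frac{|B(Y,r)\cap\{\Psi\ne0\}|}{r^n}\Big)^{1/n}\|\Psi\|_{B(Y,2r)} .$$
Hence $\Psi$ vanishes to infinite order at every density point of its zero set.

### Step 2. Zeros of infinite order are exponentially flat

**Lemma 5.** *Assume that (5) holds at $Y$ for $r=r_1$, and that $\int_{B(\pi_\alpha Y,r)}V_\alpha\le M_1r^3$ for all $\alpha$ and $r\le r_1$. If $\Psi$ vanishes to infinite order at $Y$, then*
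$$\|\Psi\|_{B(Y,r)}\le Ce^{-cr^{-1/3}}\|\Psi\|_{B(Y,r_1)}\qquad\text{for }r\le r_1 .$$
*The constants depend only on $n,a',r_1,M_1,K$ and the number of indices $\alpha$.*

The integral condition holds at regular points, and whenever each $\pi_\alpha Y$ is a Lebesgue point of $V_\alpha$.

*Proof.* Take $Y=0$ and $r$ small. Write $X=e^{-s}\omega$ and regard $\tilde f=|X|^{(n-2)/2}f$ as a function on $\mathbb R\times S^{n-1}$. Define
$$T^2=-\partial_s^2+\Theta^2,\qquad \Theta^2=-\Delta_{S^{n-1}}+\frac{(n-2)^2}4 .$$
Then $\|\tilde f\|=\||X|^{-1}f\|$ and $\|T\tilde f\|=\|\nabla f\|$, and $T^2$ corresponds to $|X|^2(-\Delta)$. The spectrum of $\Theta$ is $\frac{n-2}2+\mathbb N_0$, so $T\ge1/2$.

Let $\mathcal W=|X|^2\mathcal V1_{B_r}$. We claim that
$$\|\mathcal W^{1/2}T^{-1}\|^2\le a',\qquad \|\mathcal W^{1/2}T^{-2}\|\le Cr . \tag{7}$$
The first bound is (5). For the second, rescale a dyadic shell of radius $t\le r$ to unit size. The rescaled potentials have integral at most $M_1t^2$ over the unit ball of $\mathbb R^3$. Apply $H^2(\mathbb R^3)\subset L^\infty$ in the variable $\pi_\alpha X$, integrate over the other variables, and sum over the shells.

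For $\tau\in\frac{n-1}2+\mathbb N_0$, the operator
$$L_\tau=e^{\tau s}T^2e^{-\tau s}=(\Theta+\tau-\partial_s)(\Theta-\tau+\partial_s)$$
is a function of the commuting operators $\Theta$ and $\partial_s$. The first factor has modulus at least $T$. The second has modulus at least $\max(1/2,T-\tau)\ge T/(3\tau)$. Since $L_\tau=T^2+2\tau\partial_s-\tau^2$, we obtain
$$|L_\tau^{-1}|\le3\tau T^{-2},\qquad |L_\tau^{-1}-T^{-2}|\le C\tau^3T^{-3}.$$
With (7), this gives
$$\|\mathcal W^{1/2}L_\tau^{-1}\mathcal W^{1/2}\|\le a'+C\tau^3r . \tag{8}$$

Let $\chi$ be a cutoff supported in $B_r$ and equal to $1$ on $B_{r/2}$, and set $F=e^{\tau s}\widetilde{\chi\Psi}$. The infinite order of vanishing and (6) show that $F\in H^1(\mathbb R\times S^{n-1})$. By (1) and (6), we can write $L_\tau F=\mathcal W^{1/2}g+h$ with
$$|g|\le\mathcal W^{1/2}|F|,\qquad \|h\|\le C\tau r\|TF\|+C2^\tau r^{-\tau-1}\|\Psi\|_{B_{2r}} .$$
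Choose $\tau$ comparable to $c\,r^{-1/3}$ with $c$ small. Then (8) yields $\|g\|\le C\tau\|h\|$, and hence $\|TF\|\le C\tau^2\|h\|$. The first term in the bound for $h$ can be absorbed, and we find
$$\|\Psi\|_{B_{r/4}}\le(r/4)^{\tau+1}\|F\|\le C\tau^22^{-\tau}\|\Psi\|_{B_{2r}} .\qquad∎$$

### Step 3. Form bounds relative to the conjugated Laplacian

For $\zeta\in\mathbb R^n$ with $\lambda=|\zeta|\ge2$, set
$$p_\zeta(\xi)=|\xi|^2+2i\zeta\cdot\xi-\lambda^2,\qquad m_\zeta=|p_\zeta|+\lambda^{3/2}.$$
We identify these symbols with their Fourier multipliers. The first is $e^{\zeta\cdot X}(-\Delta)e^{-\zeta\cdot X}$.

**Lemma 6.** *Let $0\le\mu\le b(-\Delta)$ on $\mathbb R^3$, and let $\pi$ be one of the $\pi_\alpha$.*

*(i) With a universal constant $C$,*
$$\mu\circ\pi\le\frac{Cb\lambda}{|\pi\zeta|+\lambda^{1/2}}\;m_\zeta .$$

*(ii) If $|\zeta-\pi^*\pi\zeta|\le\sigma\lambda$ with $\sigma\le1/8$, then*
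$$\mu\circ\pi\le\frac b{1-4\sigma}\,m_\zeta\qquad\text{and}\qquad\mu\circ\pi\le b\,\varepsilon(\lambda)\,\lambda^{-3/2}m_\zeta^2 ,$$
*for a universal function $\varepsilon(\lambda)$ that tends to $0$ as $\lambda\to\infty$.*

*Proof.* Split $\xi=(k,\xi')$ and $\zeta=(\eta,\zeta')$, where $k=\pi\xi$ and $\eta=\pi\zeta$. We may fix $\xi'$, and rotate $\mathbb R^3$ so that $\eta=|\eta|e_1$. For a positive multiplier $m$, the inequality $\mu\le cm$ is equivalent to $\|\mu^{1/2}m^{-1}\mu^{1/2}\|\le c$.

For $q=(q_1,q_\perp)\in\mathbb R^3$ and $\gamma\le\lambda^2$, let
$$\tilde p=|q|^2-\gamma+2i\lambda q_1,\qquad \ell=\sqrt{\max(\gamma,0)}\le\lambda .$$
The key formula is
$$\frac1{|\tilde p|}\le\frac1{\sqrt{(|q|^2-\ell^2)^2+4\ell^2q_1^2}}=\frac1{2\pi}\int_0^{2\pi}\frac{d\varphi}{|q-\ell(0,\cos\varphi,\sin\varphi)|^2}. \tag{9}$$
The equality follows from $\frac1{2\pi}\int_0^{2\pi}(A-B\cos\varphi)^{-1}d\varphi=(A^2-B^2)^{-1/2}$, with $A=|q|^2+\ell^2$ and $B=2\ell|q_\perp|$. Translations in momentum commute with $\mu$. So if $q=k-k_0e_1$ for any real $k_0$, then (9) gives
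$$\|\mu^{1/2}|\tilde p|^{-1}\mu^{1/2}\|\le b. \tag{10}$$
With $\gamma=\lambda^2-|\xi'|^2-k_0^2$, we have $\operatorname{Re}p_\zeta=|q|^2-\gamma+2k_0q_1$.

*(i)* If $|k|\ge2\lambda$, then $m_\zeta\ge\frac34|k|^2$. Let now $|k|\le2\lambda$. The function $\operatorname{Im}p_\zeta$ is affine in $k_1$, and we let $k_0$ minimise its modulus on $[-2\lambda,2\lambda]$. Then $|\operatorname{Im}p_\zeta|\ge2|\eta||q_1|$ and $\lambda^{3/2}\ge\lambda^{1/2}|q_1|/4$. Set $\theta=(|\eta|+\lambda^{1/2})/\lambda\le2$. Since $|2k_0q_1|\le4\lambda|q_1|$, we get
$$m_\zeta\ge c\big(|\operatorname{Re}p_\zeta|+\theta\lambda|q_1|\big)\ge c'\theta\,|\tilde p| .$$
Thus $m_\zeta^{-1}\le\frac43|k|^{-2}+C\theta^{-1}|\tilde p|^{-1}$ for all $k$, and (10) proves (i).

*(ii)* If $|\xi'|\ge2\lambda$, then $m_\zeta\ge|k|^2+3\lambda^2$, which implies both bounds. Otherwise take $k_0=-\zeta'\cdot\xi'/|\eta|$, so that $|k_0|\le3\sigma\lambda$. Then
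$$p_\zeta-\tilde p=2\,(k_0+i|\eta|-i\lambda)\,q_1 .$$
Hence $|p_\zeta|\ge(1-4\sigma)|\tilde p|$, and the first bound follows from (10).

For the second bound, fix $M\ge1$ and write
$$\lambda^{3/2}m_\zeta^{-2}\le M^{-1}m_\zeta^{-1}+\lambda^{-3/2}1_\Sigma,\qquad\Sigma=\{|\tilde p|\le2M\lambda^{3/2}\}.$$
The first term contributes at most $2b/M$. Let $h=\lambda^{3/2}/(\ell+\lambda^{3/4})\ge\lambda^{1/2}/2$. On $\Sigma$ we have $|q_1|\le M\lambda^{1/2}$ and $\big||q_\perp|-\ell\big|\le C_Mh$. An arc of length $h$ covers a fraction at least $ch^2\lambda^{-3/2}$ of a circle of radius $\ell$. Therefore
$$\lambda^{-3/2}1_\Sigma\le\frac{C_M}{h^2}\,e^{-q_1^2/\lambda}\int_0^{2\pi}e^{-|q_\perp-\ell(\cos\varphi,\sin\varphi)|^2/h^2}\,d\varphi .$$
The convolution kernel of the right side has modulus
$$C_M\lambda^{1/2}e^{-\lambda x_1^2/4-h^2|x_\perp|^2/4}\,|J_0(\ell|x_\perp|)| .$$
Either $\ell\ge\lambda^{3/4}$ or $h\ge\lambda^{3/4}/2$. Using $|J_0(t)|\le C(1+t)^{-1/2}$ in the first case and the Gaussian in the second, we bound the kernel by $C_M\lambda^{1/2}k_\lambda(\lambda^{1/2}x)$, where
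$$k_\lambda(x)=e^{-|x|^2/32}\,(1+\lambda^{1/4}|x_\perp|)^{-1/2}\le f_1^2+f_2^2 ,$$
$$f_1=e^{-|x|^2/64}\min\Big(1,\frac{8\log_+(1/|x_\perp|)}{\log\lambda}\Big),\qquad f_2=\lambda^{-1/32}e^{-|x|^2/64}.$$
By the Schur test and the form bound on $\mu$, the contribution of $\Sigma$ is at most
$$C_M\sup_x\int\lambda^{1/2}k_\lambda\big(\lambda^{1/2}(x-y)\big)\mu(y)\,dy\le C_Mb\,\big(\|\nabla f_1\|^2+\|\nabla f_2\|^2\big)\le\frac{C_Mb}{\log\lambda}.$$
Since $M$ is arbitrary, this proves the second bound. ∎

### Step 4. Carleman estimate

Let $\phi$ be real and smooth near a compact set $\mathcal K$. We call $\phi$ *pseudoconvex* if, on $\mathcal K$, we have $\nabla\phi\ne0$ and
$$D^2\phi(\nu,\nu)+D^2\phi(e,e)>0$$
for $\nu=\nabla\phi/|\nabla\phi|$ and all unit vectors $e\perp\nu$. Set
$$P=e^{\tau\phi}(-\Delta)e^{-\tau\phi},\qquad \|f\|_\tau^2=\tau^3\|f\|^2+\tau\|\nabla f\|^2 .$$
Hörmander's estimate [Hö, Theorem 8.3.1] states that for pseudoconvex $\phi$ and large $\tau$,
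$$\|f\|_\tau\le C\|Pf\| \tag{11}$$
for all $f\in H^2$ supported in a fixed small neighbourhood of $\mathcal K$. It extends componentwise to Hilbert-valued functions.

**Proposition 7.** *Let $\phi$ be pseudoconvex on $\mathcal K$, and let $b<1$. There are $\varepsilon_0,\tau_0,C>0$, depending only on $\phi,\mathcal K,b,K$, with the following property. Let $\tau\ge\tau_0$. Suppose that for all $Z$ within distance $\tau^{-1/2}$ of $\mathcal K$, with $\zeta=\tau\nabla\phi(Z)$,*
$$\mathcal V1_{B(Z,\tau^{-1/2})}\le b\,m_\zeta,\qquad \mathcal V1_{B(Z,\tau^{-1/2})}\le\varepsilon_0\,|\zeta|^{-3/2}m_\zeta^2 . \tag{12}$$
*If $\Psi$ satisfies (1) near $\mathcal K$ and $\chi$ is a smooth cutoff supported in $\mathcal K$, then*
$$\|e^{\tau\phi}\chi\Psi\|\le C\|\chi\|_{C^2}\,\big\|e^{\tau\phi}(|\Psi|+|\nabla\Psi|)\big\|_{\operatorname{supp}\nabla\chi}. \tag{13}$$

Since $m_\zeta\ge|\zeta|^{3/2}$, both conditions in (12) hold if the first holds with $\min(b,\varepsilon_0)$ in place of $b$.

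*Proof.* Replace $\mathcal V$ by $\mathcal V1_{\mathcal K}$, and let $f=e^{\tau\phi}\chi\Psi$. By (1), we can write $Pf=\mathcal V^{1/2}g+h$, where $|g|\le\mathcal V^{1/2}|f|$ and $\|h\|$ is at most $C\tau^{-1/2}\|f\|_\tau$ plus the right side of (13). It is therefore enough to show that $\|f\|_\tau\le C\|h\|$.

Choose balls $B_j=B(Z_j,\tau^{-1/2})$ with bounded overlap, and functions $\chi_j\in C_c^\infty(B_j)$ with $\sum_j\chi_j^2=1$ and $|\partial^\beta\chi_j|\le C\tau^{|\beta|/2}$. We keep only the balls that meet $\mathcal K$. Let $p_j$ and $m_j$ be the multipliers associated with $\zeta_j=\tau\nabla\phi(Z_j)$.

The operators $P\chi_j-\chi_jp_j$ and $p_j\chi_j-\chi_jP$ are of first order, with coefficients supported in $B_j$. The first order coefficients are $O(\tau^{1/2})$ and the zeroth order ones are $O(\tau^{3/2})$. Hence, for any $F$,
$$\|(P\chi_j-\chi_jp_j)F\|+\|(p_j\chi_j-\chi_jP)F\|\le C\big(\tau^{3/2}\|F\|_{B_j}+\tau^{1/2}\|\nabla F\|_{B_j}\big). \tag{14}$$

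We first solve away the singular term. Set
$$g_j=\chi_j\mathcal V^{1/2}g,\qquad F_j=\frac{\overline{p_j}}{|p_j|\,m_j}\,g_j,\qquad F=\sum_j\chi_jF_j .$$
The first condition in (12) gives
$$\|m_j^{1/2}F_j\|=\|m_j^{-1/2}g_j\|\le b^{1/2}\|\chi_jg\| .$$
Using that condition again, for any $g'\in L^2$,
$$|\langle g',\mathcal V^{1/2}F\rangle|\le b\sum_j\|\chi_jg'\|\,\|\chi_jg\|\le b\,\|g'\|\,\|g\| .$$
Thus
$$\|\mathcal V^{1/2}F\|\le b\|g\| . \tag{15}$$
Next, $\tau^{3/2}+\tau^{1/2}|\xi|\le C\tau^{3/4}m_j(\xi)^{1/2}$, so $\|F_j\|_\tau\le C\tau^{3/4}\|\chi_jg\|$. Moreover $\|p_jF_j-g_j\|=|\zeta_j|^{3/2}\|F_j\|$ and $\sum_j\chi_jg_j=\mathcal V^{1/2}g$. With (14) and the bounded overlap, we obtain
$$\|F\|_\tau+\|PF-\mathcal V^{1/2}g\|\le C\tau^{3/4}\|g\| . \tag{16}$$

The difference $z=f-F$ lies in $H^1$, is supported near $\mathcal K$, and satisfies $Pz\in L^2$. So $z\in H^2$, and (11) and (16) give
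$$\|z\|_\tau+\|Pz\|\le C\|h\|+C\tau^{3/4}\|g\| . \tag{17}$$
By the second condition in (12), and by (14),
$$\|\mathcal V^{1/2}z\|^2\le C\varepsilon_0\tau^{-3/2}\sum_j\|m_j\chi_jz\|^2\le C\varepsilon_0\tau^{-3/2}\big(\|Pz\|^2+\|z\|_\tau^2\big).$$
Combining this with (15) and (17), we find
$$\|g\|\le\|\mathcal V^{1/2}f\|\le\big(b+C\varepsilon_0^{1/2}\big)\|g\|+C\varepsilon_0^{1/2}\tau^{-3/4}\|h\| .$$
For $\varepsilon_0$ small this gives $\tau^{3/4}\|g\|\le C\|h\|$. Then (16) and (17) give $\|f\|_\tau\le C\|h\|$. ∎

### Step 5. Conclusion

**Proof of Theorem 1(ii).** Let $\phi=\exp\big(\beta(f-f(Y)-|X-Y|^2)\big)$. For $\beta$ large, $\phi$ is pseudoconvex on a small closed ball $\mathcal K$ centred at $Y$, and no $\pi_\alpha\nabla\phi$ vanishes there. By Lemma 6(i) and (4), condition (12) holds for all large $\tau$.

Take $\chi=1$ near $Y$. On $\operatorname{supp}\nabla\chi\cap\operatorname{supp}\Psi$ we have $\phi\le1-c$ for some $c>0$, whereas $\phi(Y)=1$. Letting $\tau\to\infty$ in (13) shows that $\Psi=0$ near $Y$. ∎

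**Proof of Theorem 1(i) and Theorem 2.** We treat the two statements together.

- In Theorem 1(i), Step 1 gives a regular zero of infinite order, which we move to the origin. We set $x=X$, so the variable $X'$ is absent, and we take $t_0>0$ arbitrary.
- In Theorem 2, we move to the origin of $\mathbb R^3$ a point of $G$ that is both a density point of $G$ and a Lebesgue point of $V$. We take $t_0=2R$. By Step 1, $\Psi$ vanishes to infinite order at every point $(0,Z')$ of its domain.

In both cases it suffices to prove that $\Psi=0$ on $Q(t_0)$.

*The weight.* Let $\kappa=1/20$. Since $10^{-\kappa}>2^{-1/3}$, we can fix $L>5$ so large that
$$\vartheta=\frac{5^{-\kappa}-L^{-\kappa}}{2^\kappa-L^{-\kappa}}>2^{-1/3}.$$
We use
$$\phi=|x|^{-\kappa}-\frac{|X'|^2}{M^2}\qquad\text{on}\qquad\mathcal K=\{1/2\le|x|\le L+1,\ |X'|\le M+1\}.$$
For the function $|x|^{-\kappa}$, the pseudoconvexity expression is at least $\kappa^2|x|^{-\kappa-2}$. The first and second derivatives of the other term tend to zero uniformly on $\mathcal K$ as $M\to\infty$. So we can fix $M\ge4$, depending only on $a'$, such that:

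- $\phi$ is pseudoconvex on $\mathcal K$;
- $4^{-\kappa}-16/M^2\ge5^{-\kappa}$;
- $|\nabla_{X'}\phi|\le\sigma|\nabla\phi|$ near $\mathcal K$, where $\sigma\le1/8$ and $b:=a'/(1-4\sigma)<1$.

*Verification of (12).* For $0<t\le t_0$ and $|Z'|\le Mt_0$, let
$$\Psi_t(X)=\Psi\big((0,Z')+tX\big).$$
This function satisfies (1) with a uniformly bounded constant $K$ and with the potentials $V_\alpha^t=t^2V_\alpha(t\,\cdot)$, for which
$$b(V_\alpha^t;y,r)=b(V_\alpha;ty,tr).$$
We check that (12) holds for large $\tau$, uniformly in $t$ and $Z'$. In Theorem 2, this follows from (4) and Lemma 6(ii).

In Theorem 1(i), the weight is radial. Let $d=|\pi_\alpha Z|+\tau^{-1/2}$. Then the constant in Lemma 6(i) is at most
$$\frac Cd\;b(V_\alpha^t;\pi_\alpha Z,\tau^{-1/2}).$$
Because the origin is regular,
$$b(V_\alpha^t;\pi_\alpha Z,\tau^{-1/2})\le b(V_\alpha;0,td)\le Cd^2 .$$
Because $V_\alpha$ is form small, (4) bounds the same quantity by some $\delta(\tau)$ that tends to $0$. Taking the geometric mean of the two bounds, we see that the constant in Lemma 6(i) is at most $C\delta(\tau)^{1/2}$. Summing over $\alpha$ gives (12).

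*An interpolation inequality.* Take $\chi$ supported in $\mathcal K$ and equal to $1$ on $\{1\le|x|\le L,\ |X'|\le M\}$. On $\operatorname{supp}\nabla\chi$ we have $\phi\le2^\kappa$ where $|x|\le1$, and $\phi\le L^{-\kappa}$ elsewhere. On $Q(4)\cap\{|x|\ge1\}$ we have $\phi\ge5^{-\kappa}$. Hence (13) and (6) give, for all large $\tau$,
$$\|\Psi_t\|_{Q(4)}\le Ce^{\tau(2^\kappa-5^{-\kappa})}\|\Psi_t\|_{Q(2,M+2)}+Ce^{-\tau(5^{-\kappa}-L^{-\kappa})}\|\Psi_t\|_{Q(L+2,M+2)} .$$
We choose $\tau$ to balance the two terms. If this value lies below the admissible range, the two norms on the right are comparable and the next inequality is trivial. In all cases
$$\|\Psi_t\|_{Q(4)}\le C\,\|\Psi_t\|_{Q(2,M+2)}^{\vartheta}\,\|\Psi_t\|_{Q(L+2,M+2)}^{1-\vartheta}. \tag{18}$$
In Theorem 2, all the sets involved are relatively compact in the domain of $\Psi$ if $L_a$ is large enough in terms of $L$ and $M$.

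*Iteration.* Define
$$\mathcal N(s,\rho)=\sup_{|Z'|\le\rho}\|\Psi\|_{(0,Z')+Q(s)} .$$
Apply (18) with $t=s/2$, and cover $Q(s,(M+2)s/2)$ by a bounded number of translates of $Q(s)$. The last factor in (18) is controlled by the norm of $\Psi$ on a fixed compact set. For $s\le t_0/2$ and $\rho\le Mt_0$ we obtain
$$\mathcal N(2s,\rho)\le C\,\mathcal N(s,\rho+Ms)^\vartheta .$$
Iterating $j$ times gives
$$\mathcal N(t_0,0)\le C^{1/(1-\vartheta)}\,\mathcal N(2^{-j}t_0,Mt_0)^{\vartheta^j}.$$
Lemma 5 applies uniformly at the points $(0,Z')$ with $|Z'|\le Mt_0$. Therefore
$$\mathcal N(t_0,0)\le C\exp\big(-c\,(2^{1/3}\vartheta)^j\big).$$
Since $2^{1/3}\vartheta>1$, letting $j\to\infty$ shows that $\Psi=0$ on $Q(t_0)$. ∎

## 3. Proof of Corollary 3

*(i)* The second assertion is Theorem 1(i). For the first, suppose that $\rho_\Psi=0$ on $B(y,r)$. Then every point of $\operatorname{supp}\Psi$ satisfies $|x_j-y|\ge r$ for all $j$. The function
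$$f(X)=-\sum_{j=1}^Nj\,|x_j-y|$$
attains its maximum over $\operatorname{supp}\Psi$ at some point $Y$, and it is smooth near $Y$. The vectors $\nabla_{x_j}f(Y)$ have the distinct nonzero lengths $1,\dots,N$. Hence all the $\pi_j\nabla f(Y)$ and $\pi_{jk}\nabla f(Y)$ are nonzero. By Theorem 1(ii), $Y\notin\operatorname{supp}\Psi$, which is a contradiction.

*(ii)* Suppose that $\Psi$ vanishes on the set in question. We may assume that $G\subset B_{R'}$ for some $R'>R$. Let $a=1/2$, and choose $Y'=(y_2,\dots,y_N)$ with all $|y_j|$ and $|y_j-y_k|$ larger than $10L_aR'$.

On $(0,Y')+Q(L_aR')$ we have $|x_j|>R$ for $j\ge2$, and all the potentials except $v(x_1)$ are bounded. By Theorem 2, $\Psi=0$ on $(0,Y')+Q(R')$. The part of this set where $|x_1|>R$ has positive measure and consists of regular configurations. So $\Psi=0$ by Theorem 1(i), a contradiction.

*(iii)* We replace the other $N-1$ particles by a single extra variable. Regard $\Psi$ as a function of $x=x_1$ with values in $L^2(\mathbb R^{3(N-1)},\mathbb C^q)$.

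Let $\mathfrak a$ be the form of $H^{N-1}(v)+c_1$. Since $a<1$ and $w$ is infinitesimally form-bounded, we can choose $c_1$ so that $\mathfrak a[e]$ is equivalent to $\|e\|^2_{H^1}$. Set
$$W(x)=\sum_{j\ge2}w(x-x_j)-E-c_1 .$$
The assumption on $w^2$ gives $\|W(x)e\|\le K\,\mathfrak a[e]^{1/2}$, uniformly in $x$.

Let $\mathcal Q$ be the space of $e\in H^1$ that vanish almost everywhere outside $S'$. Let $\mathcal H$ be its closure in $L^2$, and $P_{\mathcal H}$ the orthogonal projection onto $\mathcal H$. The restriction of $\mathfrak a$ to $\mathcal Q$ is closed, and it defines a positive self-adjoint operator $A$ on $\mathcal H$. Put
$$\Phi=1_S(x)\Psi=1_{S'}(X')\Psi .$$
The two expressions together show that $\Phi\in L^2(\mathbb R^3,\mathcal Q)$, and the second shows that $\Phi\in H^1(\mathbb R^3,\mathcal H)$.

For $e\in\mathcal Q$ and almost every $x$, we claim that $\mathfrak a(e,\Psi(x))=\mathfrak a(e,\Phi(x))$. This is clear for $x\in S$. For $x\notin S$, the function $\Psi(x)$ and its gradient vanish almost everywhere on $S'$, while $e$ and its gradient vanish almost everywhere outside $S'$. Both sides are then zero. Testing the Schrödinger equation against $f(x)e$, with $f\in C_c^\infty(\mathbb R^3)$, we obtain
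$$-\Delta_x\Phi+v\Phi+A\Phi+P_{\mathcal H}W\Phi=0$$
in the weak sense.

Now define
$$U(x,t)=e^{it\sqrt A}\,\Phi(x),\qquad (x,t)\in\mathbb R^4 .$$
Then $U\in H^1_{\rm loc}(\mathbb R^4,\mathcal H)$, with $|U|=\|\Phi(x)\|$ and $|\partial_tU|^2=\mathfrak a[\Phi(x)]$. Pairing with vectors in bounded spectral subspaces of $A$ shows that
$$\Delta_{x,t}U=vU+e^{it\sqrt A}P_{\mathcal H}W\Phi .$$
Consequently
$$|\Delta_{x,t}U|\le|v(x)|\,|U|+K|\nabla U| ,$$
which is (1) in $\mathbb R^4$.

Suppose that the complement of $S$ has positive measure. Since $U=0$ for $x\notin S$, Theorem 2 with $R$ arbitrarily large gives $U=0$, that is, $1_S(x_1)\Psi=0$. The complements of $S$ and $S'$ satisfy the same hypothesis. So if $S$ also had positive measure, we would get $1_{\mathbb R^3\setminus S}(x_1)\Psi=0$, and therefore $\Psi=0$. ∎
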